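\documentclass[11pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}\newcommand{\dd}{\mathbf{d}}\newcommand{\qq}{\mathbf{q}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fh}{\mathfrak{h}}
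\newcommand{\cE}{\mathcal{E}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cO}{\mathcal{O}}

\title{The Zariski dense Deligne-Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every non-rigid tuple of conjugacy classes of $\GL_n(\CC)$, we decide whether the classes contain matrices with product one generating a group whose Zariski closure contains $\SL_n$. Besides Crawley-Boevey's root condition and invariant bilinear forms, there are four obstructions. All four belong to two-dimensional character varieties, and two of them are sporadic, in ranks $9$ and $15$. We also list the Lie-irreducible monodromy groups of very general solutions. The main step degenerates a connection to a Higgs bundle whose spectral curve consists of an elliptic curve and the zero section.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

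\section{Introduction}

Let $n\ge2$ and let $C_1,\dots,C_k$ be non-scalar conjugacy classes of $\GL_n=\GL_n(\CC)$. A \emph{solution} is a tuple of matrices $A_j\in C_j$ with $A_1\cdots A_k=1$. How large can the group generated by a solution be? The Deligne-Simpson problem \cite{Sim} asks when it can be irreducible. Here we ask when a solution can be \emph{dense}, meaning that the Zariski closure of this group contains $\SL_n$. Scalar classes are omitted because they can be absorbed into the others.

\subsection{The root criterion}\hfill

For each $j$ choose $\xi_{[j,0]},\dots,\xi_{[j,\nu_j]}\in\CC^*$ with $\prod_i(A_j-\xi_{[j,i]})=0$, and put
\[
d_{[j,i]}=\rk\prod_{i'<i}(A_j-\xi_{[j,i']}).
\]
These numbers form a dimension vector $\dd$ on the star-shaped quiver with centre $\star=[j,0]$ and legs $[j,1],\dots,[j,\nu_j]$. The differences $d_{[j,i]}-d_{[j,i+1]}$ form a partition of $n$, the \emph{type} of $C_j$. It is the union of the transposed Jordan partitions of the eigenvalues.

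Let $e_v$ be the simple roots and $(-,-)$ the Cartan form. Put
\[
p(\beta)=1-\tfrac12(\beta,\beta),\qquad \qq^\beta=\prod\xi_{[j,i]}^{\beta_{[j,i]}-\beta_{[j,i+1]}},
\]
so that $2p(\dd)=\sum_j\dim C_j-2n^2+2$. The set $\Sigma_\qq$ consists of the positive roots $\beta$ with $\qq^\beta=1$ such that $p(\beta)>\sum p(\beta_s)$ whenever $\beta$ is a sum of two or more positive roots $\beta_s$ with $\qq^{\beta_s}=1$.

\begin{Thm}\label{DS}
An irreducible solution exists if and only if $\dd\in\Sigma_\qq$.
\end{Thm}

This was conjectured by Crawley-Boevey \cite{CB}. Sufficiency is due to Crawley-Boevey and Shaw \cite{CBS}, and necessity to Shu \cite{Shu25} and to Crawley-Boevey and Hubery \cite{CBH}; see also Hennecart \cite{Hen}. Up to conjugation, the irreducible solutions form a smooth variety of dimension $2p(\dd)$. The tuple is \emph{rigid} if $p(\dd)=0$.

\subsection{The main results}\hfill

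Write $\omega=e^{2\pi i/3}$, and let $\tau$ denote the flip of a tensor square. A class is \emph{$t$-divisible} if it contains a matrix $B^{\oplus t}$. Consider the following conditions.

\begin{itemize}
\item[(\textbf{Bil})] We have $n\ge3$, and there are $c_j\in\CC^*$ with $\prod c_j^2=1$ such that every $c_j^{-1}C_j$ is closed under inversion and
\[
\Big|\sum_jo_j-(k-2)n\Big|=2p(\dd)+2 .
\]
Here $o_j$ counts the Jordan blocks of $C_j$ of odd size with eigenvalue $\pm c_j$.
\item[(\textbf{Euc})] There are positive integers $m_j$ with $\sum(1-1/m_j)=2$ such that every $A_j^{m_j}$ is scalar.
\item[(\textbf{Ind})] For some $t\ge2$, two of the classes are invariant under multiplication by $t$-th roots of unity, and all the others are $t$-divisible.
\item[(\textbf{Ten})] We have $n=9$ and $k=3$. Up to order, and up to scalars with product one, the classes are those of $\tau$, $\diag(1,\omega,\omega^2)\otimes1$ and $\tau(1\otimes u)$ on $\CC^3\otimes\CC^3$, for some $u\in\SL_3$.
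\item[(\textbf{Ext})] We have $n=15$ and $k=4$, and $C_j$ is the class of $\Lambda^2(b_j^{\oplus3})$. Here the $b_j\in\GL_2$ are non-scalar, three of them have trace zero, and $\prod\det b_j=\omega^{\pm1}$.
\end{itemize}

\begin{ThmA}\label{A}
Suppose that $p(\dd)\ge1$.
\begin{itemize}
\item[(i)] If $p(\dd)=1$, a dense solution exists if and only if $\dd\in\Sigma_\qq$ and none of the five conditions holds.
\item[(ii)] If $p(\dd)\ge2$, a dense solution exists if and only if $\dd\in\Sigma_\qq$ and {\rm(\textbf{Bil})} does not hold.
\end{itemize}
\end{ThmA}

Most of the work concerns (i), where the index of rigidity is zero. Such tuples exist in every rank and with any number $k\ge3$ of classes. Middle convolution reduces them to four affine families, but it changes the monodromy group, so this reduction does not answer our question.

The proof also identifies the groups that can replace $\SL_n$.

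\begin{ThmA}\label{B}
Suppose that $\dd\in\Sigma_\qq$ and $p(\dd)\ge1$. Let $G$ be the derived group of the identity component of the Zariski closure of a very general solution. Then $G$ acts reducibly if and only if $p(\dd)=1$ and {\rm(\textbf{Euc})} or {\rm(\textbf{Ind})} holds. Otherwise $G$ is $\SL_n$, $\Sp_n$, $\SO_n$, or the image of one of the following representations:
\[
\begin{array}{c|ccccccc}
\text{group}&G_2&\Spin_7&\SL_3&\SL_2^3&\SL_3^2&\SL_6&\SL_6\\\hline
\text{module}&\CC^7&\text{spin}&\text{adjoint}&(\CC^2)^{\otimes3}&\CC^3\otimes\CC^3&\Lambda^2\CC^6&\Lambda^3\CC^6\\
n&7&8&8&8&9&15&20
\end{array}
\]
Each of these seven occurs for some tuple with $p(\dd)=1$.
\end{ThmA}

We do not treat rigid tuples. They have at most one irreducible solution up to conjugation, and the question becomes that of computing one particular group. Further obstructions then appear, such as the finite hypergeometric groups classified by Beukers and Heckman \cite{BH}.

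The condition (\textbf{Bil}) is a failure of Scott's inequality \cite{Sco} for a symmetric or exterior square; such failures were used for Hurwitz groups in \cite{DTZ}. Larsen, Lubotzky and Marion \cite{LL,LLM} construct dense representations of many Fuchsian groups by comparing deformation spaces, and Lemma \ref{generic} is a form of their principle. Gerhardt \cite{Ger} solved the density problem for $\SL_n$ without the relation $A_1\cdots A_k=1$.

\subsection{Strategy of the proof}\hfill

Every deformation of a very general solution stays inside its monodromy group $H$. This makes many Euler characteristics vanish. Combined with Theorem \ref{DS} on covers of $\PP^1$, the vanishing reduces us to the Lie-irreducible case.

We then find a torus in $H$ whose nonzero weights form a segment, a triangle, a square or a hexagon. It comes from degenerating a connection to a Higgs bundle, and is an analogue of Ramis's exponential torus. Recognising a group from such a torus is the method of Katz \cite[Chapter 1]{Katz}. When the weights have multiplicity one, our group theory overlaps with the theorems of Kostant and Gabber given there.

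For $p(\dd)=1$ the multiplicity can be any integer $l$, and the torus alone does not exclude $E_6$ or the spin groups. We therefore take the degeneration to second order and vary it over the moduli space of stable bundles of rank $l$ on an elliptic curve. This gives the lower bound of Proposition \ref{torus}(iii), which does exclude them.

\section{The proof}\label{S2}

This section proves Theorem \ref{A} and the classification in Theorem \ref{B}. One ingredient, Proposition \ref{torus}, is deferred to \S\ref{S3}. We assume throughout that $\dd\in\Sigma_\qq$ and $p=p(\dd)\ge1$. Solutions are regarded as local systems on $\PP^1\setminus S$, where $S=\{x_1,\dots,x_k\}\subset\mathbb{Q}$.

\subsection{Euler characteristics}\hfill

Let $W$ be a semi-simple local system on the complement of a finite set in a compact curve $X$ of genus $g$. We write $H^i(W)=H^i(X,j_*W)$, where $j$ is the inclusion. Then $h^0=h^2$ is the dimension of the invariants, and
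\begin{equation}\label{chi}
\chi(W)=(2-2g)\rk W-\sum_x\operatorname{codim}W^{I_x},
\end{equation}
where $I_x$ is the local monodromy group. Finite direct images preserve cohomology, and finite pull-backs are injective on it. An irreducible $L$ is \emph{non-rigid} if $H^1(\End L)\ne0$.

On $\PP^1$ we may take the lists $\xi$ long enough to serve for two local systems $L,L'$. Then \eqref{chi} gives $\chi(\Hom(L,L'))=(\dd_L,\dd_{L'})$.

We use standard facts on roots from \cite[Chapters 4 and 5]{Kac}. A positive imaginary root $\dd$ is obtained by increasing reflections from a unique vector $\dd^0$ of the fundamental region. If $p(\dd)=1$, then $\dd^0=l\delta$, where $\delta$ is the minimal imaginary root of a subdiagram of type $\tilde D_4,\tilde E_6,\tilde E_7$ or $\tilde E_8$. In that case every class is $l$-divisible, and $\dd\in\Sigma_\qq$ implies that
\begin{equation}\label{order}
\qq^{\dd/l}\text{ has order exactly }l.
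\end{equation}
For $\dd=l\delta$ itself, \eqref{order} is equivalent to $\dd\in\Sigma_\qq$.

\begin{Lem}\label{pair}
Let $L,L'$ be irreducible non-rigid local systems on a punctured $\PP^1$. Then $\chi(\Hom(L,L'))\le0$. If equality holds, they have the same rank and the same local monodromies, and $\chi(\End L)=0$.
\end{Lem}
\begin{proof}
Apply one Weyl group element to both dimension vectors, so as to obtain positive imaginary roots $\alpha,\alpha'$ with $\alpha$ in the fundamental region. Then $(\alpha,\alpha')\le0$.

Suppose that equality holds. Then $(\alpha,e_v)=0$ for every $v$ in the support $J$ of $\alpha'$, which is connected, contains $\star$ and is not Dynkin. The vector $\alpha|_J$ is nonzero and $(\alpha|_J,e_v)\ge0$ on $J$. Hence $J$ is affine and $\alpha|_J$ is a multiple of its $\delta$. It follows that $\alpha$ vanishes at the neighbours of $J$, so both $\alpha$ and $\alpha'$ are multiples of $\delta$. By Theorem \ref{DS} and \eqref{order}, they are equal.
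\end{proof}

\subsection{The generic monodromy group}\hfill

We need the following theorem of Shu \cite[Theorem 1]{Shu26}; for $p=1$ see also \cite[Proposition 4.2]{Shu25}.

\begin{Thm}\label{irr}
The character variety with monodromies in the closures of given conjugacy classes is irreducible if it is nonempty. Hence so is the variety of irreducible solutions.
\end{Thm}

For an irreducible local system $V$, let $H_V$ be the Zariski closure of the group generated by its monodromy and the scalars. It is reductive, so it is the stabiliser of its invariants in the spaces $\End(V^{\otimes\nu})$.

\begin{Lem}\label{generic}
For very general solutions $V$, the groups $H_V$ are conjugate to one group $H$ defined over $\bar{\mathbb{Q}}$. A dense solution exists if and only if $H=\GL_n$. If $\fh=\operatorname{Lie}H_V$, then $\End V/\fh$ has no cohomology, and $h^1(\fh)=2p$.
\end{Lem}
\begin{proof}
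Every reductive subgroup of $\GL_n$ is conjugate to one defined over $\bar{\mathbb{Q}}$; see \cite[\S10]{Mar}. In particular there are countably many up to conjugacy. Choose $H$ minimal among those containing the scalars into which a dense set of irreducible solutions can be conjugated. These sets are constructible, so the first assertion follows from Theorem \ref{irr}. The second follows from semicontinuity of the invariants in $\End(V^{\otimes\nu})$.

The tangent space to the variety of solutions, modulo coboundaries, is $H^1(\End V)$. By generic smoothness it is spanned, for very general $V$, by cocycles with values in $\fh$. As $\fh$ is a direct summand of $\End V$, we get $H^1(\End V/\fh)=0$. The groups $H^0$ and $H^2$ vanish because $\fh$ contains the scalars.
\end{proof}

From now on $V$ is very general and $H=H_V$.

\subsection{An elliptic torus}\label{ml}\hfill

If $p=1$, define $l$ and $\delta$ by $\dd^0=l\delta$. If $p\ge2$, put $l=1$ and choose an affine $\delta\le\dd^0$ as follows.

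Let $n_0=d^0_\star$. The parts of $\dd^0$ do not increase along the legs. If at least four legs meet its support, take $\tilde D_4$. Otherwise there are three, with $w_1\le w_2\le w_3$ parts, and their largest parts satisfy $a_1+a_2+a_3\le n_0$.
\begin{itemize}
\item If $w_1\ge3$, take $\tilde E_6$.
\item If $w_1=2$ and $w_2\ge4$, take $\tilde E_7$; this is possible as $d^0_{[1,1]}\ge a_2+a_3\ge2$.
\item Otherwise $w_1=2$, $w_2=3$ and $w_3\ge6$. Then $2\le a_2\le n_0/2-1$, so $d^0_{[1,1]}\ge3$, $d^0_{[2,1]}\ge4$ and $d^0_{[2,2]}\ge2$. Take $\tilde E_8$.
\end{itemize}
In all cases put $m=\delta_\star\in\{2,3,4,6\}$ and $\zeta=e^{2\pi i/m}$. Note that $m=2$ implies $k\ge4$, and that $l\ge2$ implies $p=1$.

\begin{Prop}\label{torus}
There is a torus $T\subset H$ with character group $\ZZ[\zeta]\subset\CC$ having the following properties.
\begin{itemize}
\item[(i)] The nonzero weights of $V$ are the $m$-th roots of unity, each with multiplicity $l$.
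\item[(ii)] If $T$ centralises a simple ideal of $\fh$, it centralises all its $H$-conjugates.
\item[(iii)] For distinct nonzero weights $\lambda,\lambda'$, the projection of $\fh$ to $\Hom(V_\lambda,V_{\lambda'})$ is either zero or of dimension at least $l^2/|\lambda-\lambda'|^2$.
\end{itemize}
\end{Prop}

Let $\gamma$ be the cocharacter of $T$ with $\gamma(1)=1$ and $\gamma(\zeta)=-1,-1,0,1$ for $m=2,3,4,6$ respectively. It splits $V=V^+\oplus V^0\oplus V^-$ with weights $1,0,-1$. If $m\ne6$, then $V^\pm$ are weight spaces of $T$. If $m=6$, then $V^\pm=V_{\pm1}\oplus V_{\pm\zeta}$. Also $V^0\ne0$ when $m\ge3$.

\begin{Lem}\label{small}
If $m=6$ and $n\le9$, then $k=3$. If moreover $n=9$, the types are $(333,522,41^5)$, $(63,3222,31^6)$, $(63,333,1^9)$, or $(54,x,y)$ where $x$ has three parts.
\end{Lem}
\begin{proof}
The inequality $a_1+a_2+a_3\le n_0$ leaves $(33,222,1^6)$, $(44,332,1^8)$ and $(54,333,1^9)$ for $\dd^0$. Reflections on the legs permute parts. In rank $r$, a reflection at $\star$ selects a part, possibly zero, of each of the three partitions. If these parts are $a,b,c$, it adds $r-a-b-c$ to each of them and to the rank.

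From $(33,222,1^6)$ we reach $(43,322,1^7)$ in rank $7$. In rank $8$ we reach
\[
(53,2222,31^5),\quad(53,332,1^8),\quad(44,422,1^8),\quad(44,332,21^6).
\]
In rank $9$ we reach the first three types of the statement, together with $(54,432,21^7)$ and $(54,333,221^5)$. From $(44,332,1^8)$ we reach $(54,432,1^9)$ and $(54,333,21^7)$. Making a fourth partition nontrivial would raise the rank by $2r-a-b-c$, which is at least $6$ in each case.
\end{proof}

\subsection{Reduction to the Lie-irreducible case}\hfill

All covers in this subsection are connected and unramified outside $S$. Suppose that $V=f_*W$ for a cover $f:X\to\PP^1$ of degree greater than one. Then $\fh\subset f_*\End W$. Let $Z$ be a non-diagonal component of the normalisation of $X\times_{\PP^1}X$, with projections $f_1,f_2$. The direct image of $\Hom(f_1^*W,f_2^*W)$ is a summand of $\End V/\fh$, so
\begin{equation}\label{Z}
H^*(\Hom(f_1^*W,f_2^*W))=0.
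\end{equation}

\begin{Lem}\label{induced}
If $X$ has positive genus, then $p=1$ and {\rm(\textbf{Euc})} holds. If $V\cong V\otimes F$ for a nontrivial $F$ of rank one, then $p=1$ and {\rm(\textbf{Euc})} or {\rm(\textbf{Ind})} holds.
\end{Lem}
\begin{proof}
Let $X$ have positive genus. By \eqref{chi} and \eqref{Z}, every $Z$ has genus one and the local system in \eqref{Z} has trivial local monodromies. So $X$ has genus one and each $Z\to X$ is unramified. Hence all points of $X$ over $x_j$ have the same ramification index $m_j$, and $\sum(1-1/m_j)=2$. Moreover $A_j^{m_j}$ acts trivially on the maps between any two distinct blocks of $V$, so it is scalar. Finally $\dim C_j\le n^2(1-1/m_j)$ gives $p=1$.

For the second assertion, we may take $F$ of prime order $t$. Then $V=f_*W$ for a cyclic cover of degree $t$. We may assume that it has genus zero, so it has two branch points. The two classes at these points are invariant under $t$-th roots of unity. Since $H^1(\fh)\ne0$, the irreducible $W$ is non-rigid. By \eqref{Z} and Lemma \ref{pair}, its Galois conjugates have the same local monodromies and $\chi(\End W)=0$. Thus the other classes are $t$-divisible and $\chi(\End V)=0$.
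\end{proof}

Let $\fg$ be the sum of those minimal $H$-stable ideals of $[\fh,\fh]$ whose $H^1$ is nonzero, and let $G$ be the corresponding connected group. If $G$ acts irreducibly, then $\fh=\CC\oplus\fg$, and $G$ is the group of Theorem \ref{B}.

\begin{Prop}\label{Lie}
If $G$ acts reducibly, then $p=1$ and {\rm(\textbf{Euc})} or {\rm(\textbf{Ind})} holds.
\end{Prop}
\begin{proof}
Let $\mathfrak z$ be the centre of $\fh$. Then $V$ is a direct image from the cover $f$ parametrising the weights of $\mathfrak z$, and $\mathfrak z\subset f_*\CC$. If $H^1(\mathfrak z)\ne0$, this cover has positive genus and Lemma \ref{induced} applies. So assume $H^1(\mathfrak z)=0$. Then $\fg\ne0$ and $H^1(\End V/\fg)=0$. We will find a nontrivial $F$ with $V\cong V\otimes F$.

Now let $f:X\to\PP^1$ parametrise the $G$-isotypic components of $V$. Projective representations of free groups lift, so Clifford theory gives $V=f_*(U\otimes R)$. Here $G$ acts projectively, irreducibly on $U$ and trivially on $R$. Since $\fg\subset f_*\End U$, every pull-back $U'$ of $U$ is irreducible and non-rigid.

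The same holds for $U'\otimes F$ if $F$ is irreducible and either has finite monodromy or is a constituent of $\Hom(R',R'')$, for pull-backs $R',R''$ of $R$. Indeed, an invariant endomorphism of $U'\otimes F$ commutes with $G$ and so lies in $\End F$, while $\End U'$ is a summand of $\End(U'\otimes F)$. Note also that $U'$ cannot have scalar local monodromies on a curve of genus one, since its projective monodromy is not abelian.

Suppose first that $\deg f=1$. Then $\rk R>1$. If $F$ is a constituent of the traceless part of $\End R$, then $\Hom(U,U\otimes F)$ has no cohomology. By Lemma \ref{pair}, $F$ has rank one. It is nontrivial and $V\cong V\otimes F$.

Suppose now that $\deg f>1$. By \eqref{Z} and the remark on genus one, every $Z$ has genus zero. Take a constituent $F$ of $\Hom(f_1^*R,f_2^*R)$. By Lemma \ref{pair},
\begin{equation}\label{same}
\rk F=1,\text{ and $f_1^*U$ and $f_2^*U\otimes F$ have the same local monodromies.}
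\end{equation}
The lemma also gives $\chi(\End U\otimes f_{1*}\CC)=0$. Applying it on $X$, we find that $\chi(\End U)=0$, that each constituent of $f_{1*}\CC$ has rank one, and that twisting by it preserves the local monodromies of $U$.

The Galois closure $Y$ of $f$ is the compositum over $X$ of the curves $Z$. So $Y\to X$ is abelian, and twisting by any of its characters preserves the local monodromies of $U$. Therefore $\chi(\End U|_Y)=0$, and $Y$ has genus zero.

The character varieties containing $U$ and $U|_Y$ are thus irreducible surfaces. Pull-back is generically finite, hence dominant. It follows that every irreducible local system on $Y$ with the local monodromies of $U|_Y$ is invariant under $\Gal(Y/X)$. By \eqref{same}, this group fixes every $\Gal(Y/\PP^1)$-conjugate of $U|_Y$ up to a rank one twist. So it fixes every $G$-isotypic component of $V$, which means that $Y=X$.

By \eqref{same}, the group $\Gal(X/\PP^1)$ preserves the types of the local monodromies of $U$. It therefore preserves the set of three or four punctures whose legs meet the support of $\dd_U^0$. Hence it embeds in the symmetric group $S_4$, and has a nontrivial character $F$. Again $V\cong V\otimes F$.
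\end{proof}

\subsection{Groups that are not simple}\hfill

An operator that exchanges the two factors of a tensor square is conjugate to some $\tau(1\otimes u)$, with $u\in\GL_r$. If $u$ has eigenvalues $u_i$, then its eigenvalues are the $u_i$ and the $\pm\sqrt{u_iu_{i'}}$ for $i<i'$. If $u$ is scalar, its type is $(\binom{r+1}2,\binom r2)$. Otherwise its type has at least four parts, as one sees by restricting to a plane on which $u$ is not scalar. For $r=3$, its type is $(3222)$ or $(32211)$ if $u$ has type $(21)$, and all its parts are at most $2$ if $u$ is regular.

\begin{Prop}\label{nonsimple}
Suppose that $G$ acts irreducibly and is not simple. Then $G$ is $\SO_4$, or the image of $\SL_2^3$ with $n=8$, or the image of $\SL_3^2$ with $n=9$. In the last case $p=1$ and {\rm(\textbf{Ten})} holds.
\end{Prop}
\begin{proof}
Write $V=U_1\otimes\dots\otimes U_s$ according to the simple factors. We have $T\subset G$, and we claim that $T$ acts nontrivially on each $U_i$. For $l=1$ this follows from multiplicity one. For $l\ge2$ we have $h^1(\fg)=2$. Every $H$-stable ideal of $\fg$ is an orthogonal local system, so its $h^1$ is even. Hence $H$ permutes the factors transitively, and Proposition \ref{torus}(ii) applies.

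\emph{The case $m=2$.} Here $s=2$, and $T$ has two weights on each factor. If $l=1$, then $G=\SO_4$. Let $l\ge2$, so that both factors have the same dimension $r$. From $\dim V^+=\dim V^-$ we get $l=a(r-a)$, where $a$ is the multiplicity of a weight of $U_1$. As $l$ divides $r^2$, we have $r=2a$, $l=a^2$ and $n=4l$.

At least two of the $A_j$ exchange the factors. Their types are divisible by $l$, whereas $2a^2\pm a$ is not. So both have type $(l,l,l,l)$, and their classes have dimension $12l^2$. There are at least two further classes, each of dimension at least $6l^2$. This contradicts $\sum\dim C_j=32l^2$.

\emph{The case $m\ge3$.} The weight set $P$ of $V$ is the Minkowski sum of the weight sets $P_i$ of the $U_i$. Each edge of the polygon $P$ contains only two weights, so it comes from exactly one $P_i$. This excludes $m=3$. A square is a sum of two segments. A hexagon is a sum of three segments, of two triangles, or of a segment and a parallelogram. Each $P_i$ consists of its vertices, since otherwise $P$ would have two points that are not vertices.

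Adjacent vertices of $P$ differ in one summand only. So all weights of $U_i$ have the same multiplicity $a_i$, and $l=\prod a_i$. Since $U_i$ is irreducible, $\fg$ has a nonzero component along some edge of $P_i$. Its component along the corresponding edge of $P$ is nonzero and of dimension at most $a_i^2$. Proposition \ref{torus}(iii) gives $l^2\le2a_i^2$ for every $i$, so $l=1$.

The dimensions of the factors are therefore $(2,2)$, $(2,2,2)$, $(2,4)$ or $(3,3)$. In the last two cases $k=3$ by Lemma \ref{small}. The case $(2,4)$ contradicts the definition of $\fg$, because irreducible local systems of rank two with three punctures are rigid.

In the case $(3,3)$, either none or two of the $A_j$ exchange the factors. If none does, both $U_i$ are non-rigid, so all their local monodromies are regular. Then all eigenspaces of the $A_j$ have dimension at most $3$, contrary to Lemma \ref{small}.

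So two of them do, and $U_1$ gives a non-rigid local system on a double cover of genus zero with four punctures. By Lemma \ref{small} and the types of $\tau(1\otimes u)$, the tuple has type $(63,3222,31^6)$ or $(63,333,1^9)$. In the first case the classes of $U_1$ have total dimension at most $0+4+6+6<18$, so $U_1$ is rigid, a contradiction.

In the second case $p=1$, and the three non-scalar classes of $U_1$ are regular. Thus $A_2=u'\otimes u''$ has a cubic minimal polynomial, with $u',u''$ regular. This forces both to be semi-simple, with eigenvalues proportional to $1,\omega,\omega^2$. Rescale the tuple so that $A_1$ is conjugate to $\tau$ and $A_2^3=1$. There is a character of $H$ sending $g'\otimes g''$ and $\tau(g'\otimes g'')$ to $\det g'\det g''$. It is trivial on $A_1$ and $A_2$, hence on $A_3$. This is (\textbf{Ten}).
\end{proof}

\subsection{Simple groups}\hfill

Suppose that each $c_j^{-1}C_j$ is closed under inversion and $\prod c_j^2=1$. Write $A_j\sim B_j^{\oplus l}$. Then $\qq^{\dd/l}=\prod\det B_j$ has square one. So \eqref{order} gives
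\begin{equation}\label{l2}
l\le2\quad\text{if {\rm(\textbf{Bil})} holds, or if $V$ is an irreducible self-dual $G$-module.}
\end{equation}

\begin{Prop}\label{simple}
Suppose that $G$ is simple, acts irreducibly, and is not $\SL_n$, $\Sp_n$ or $\SO_n$. Then $(G,V)$ appears in the table of Theorem \ref{B}. If $V=\Lambda^2\CC^6$, then $p=1$ and {\rm(\textbf{Ext})} holds.
\end{Prop}
\begin{proof}
Make $\gamma$ dominant, and let $\varpi,\varpi^*$ be the highest weights of $V,V^*$. Then
\[
\langle\varpi,\gamma\rangle=\langle\varpi^*,\gamma\rangle=1.
\]
We list the solutions up to diagram automorphisms, omitting the standard modules. Write $\varpi_i$ and $\varpi_i^\vee$ for the fundamental weights and coweights, and $\theta^\vee$ for the coroot of the highest root.

For $\SL_r$ one has $\langle\varpi_a+\varpi_{r-a},\varpi_i^\vee\rangle=\min(a,r-a,i,r-i)$. This leaves the following pairs: the adjoint module with any $\varpi_i^\vee$; $\varpi_a+\varpi_{r-a}$ with $\varpi_1^\vee$; $\varpi_a$ with $\theta^\vee$; $\varpi_{r/2}$ with $\varpi_2^\vee$ or $2\varpi_1^\vee$; and $\varpi_2$ or $2\varpi_1$ with $\varpi_{r/2}^\vee$.

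In types $B,C,D$, standard coordinates leave these pairs: $(1,\dots,1,0,\dots,0)$ with $\gamma=(1,0,\dots,0)$; $(2,0,\dots,0)$ or $(1,1,0,\dots,0)$ with $\gamma=(\frac12,\dots,\frac12)$; spin modules with $\gamma=(1,1,0,\dots,0)$ or $(2,0,\dots,0)$; and a half-spin module of $D_6$ with the grading $6+20+6$.

For the exceptional groups there remain the smallest modules of $G_2,F_4,E_6,E_7$ with $\theta^\vee$, and the adjoint modules of $E_6,E_7$. For these $\dim V^+=2,6,6,12,16,27$.

If $V$ is self-dual, then $\dim V^+\in\{1,2,4\}$ by \eqref{l2}. We are left with the following cases, of which the first four are those that are not self-dual.
\begin{itemize}
\item[(a)] $\gamma=\theta^\vee$, and $V$ is $\Lambda^a\CC^r$ with $2\le a<r/2$, a half-spin module of $D_r$ with $r\ge5$ odd, or the $27$-dimensional module of $E_6$. Here $\dim V^+\ge3$.
\item[(b)] $V$ is a half-spin module of $D_r$ with $r\ge5$ odd, and $\gamma=2\varpi_1^\vee$.
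\item[(c)] $\varpi=2\varpi_r$ for $D_r$ with $r\ge5$ odd, and $\gamma=\varpi_1^\vee$.
\item[(d)] $V=\Sym^2\CC^{2s}$ with $s\ge2$ or $V=\Lambda^2\CC^{2s}$ with $s\ge3$, and $\gamma=\varpi_s^\vee$.
\item[(e)] $\dim V^+=2$, and $(G,V)$ is one of the first three entries of the table.
\item[(f)] $\dim V^+=4$, and $V$ is the spin module of $\Spin_7$ or $\Spin_9$, the adjoint module of $\SL_4$ or $\SL_5$, the module $\varpi_2$ of $\Sp_6$, or the module $\Lambda^3\CC^6$ of $\SL_6$.
\end{itemize}

In case (a), the part of $\fg$ of $\gamma$-degree $2$ is a line. Its generator is a $T$-weight vector and maps $V^-$ isomorphically onto $V^+$. If $m\ne6$, Proposition \ref{torus}(iii) gives $\dim V^+=l\le2$. If $m=6$, the generator maps $V_{-\zeta}$ onto $V_1$, so $l^2\le3$ and $\dim V^+=2$. Both are contradictions.

In case (b) we have $V^0=0$, so $m=2$ and $l=2^{r-2}$. The degree $2$ part of $\fg$ has dimension $2r-2<l^2/4$, again a contradiction. In case (c), the number $2n/\dim V^+=8-4/r$ is not an integer, although $l$ divides $n$.

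In case (f) we have $m=6$ and $l=2$. So $n$ is even and at least $12$, which excludes $\Spin_7$ and $\SL_4$. The argument for (a) excludes $\Spin_9$. The three cocharacters $\lambda\mapsto\gamma(\omega^i\lambda)$ have sum zero, and for each of them $\dim V^+=4$. For $\SL_5$ and $\Sp_6$ they would all be conjugate to $\pm\varpi_1^\vee$, and three such coweights cannot have sum zero. Only $\Lambda^3\CC^6$ remains.

In case (d), write $\CC^{2s}=U^+\oplus U^-$ according to $\gamma$. If $m=6$, then $T$ has exactly two weights on $V^+$, with equal multiplicities. This is impossible for $\Sym^2U^+$. For $\Lambda^2U^+$ it forces multiplicities $(s-1,1)$ on $U^+$ and then $s=4$; but $l=3$ does not divide $n=28$. So $m\ne6$, and $T$ is scalar on $V^\pm$, hence on $U^\pm$. Thus $T$ has rank one and $m=2$. Now $l=s(s\pm1)/2$ divides $n=s(2s\pm1)$ only for $\Lambda^2\CC^6$, with $l=3$.

It remains to determine the classes in this last case. Here $p=1$ and $V=\Lambda^2U$, where $U$ is an irreducible local system of rank $6$ with $h^1(\End U)=2$. Let $u_j$ be its local monodromies and $z_j$ the dimensions of their centralisers. The $c^2$-eigenspace of $\Lambda^2u_j$ has dimension
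\begin{equation}\label{eig}
\tfrac12\big(\dim\Hom(c^2u_j^{-1},u_j)-o\big)\le\tfrac12z_j .
\end{equation}
Here $\Hom$ denotes intertwiners, and $o$ counts the odd Jordan blocks of $u_j$ with eigenvalue $\pm c$. Equality requires $o=0$ and $u_j\sim c^2u_j^{-1}$.

An eigenspace of dimension $12$ would force $u_j$ to have type $(51)$, but then all eigenspaces have dimension at most $11$. So each $C_j$ is three times a class of $\GL_5$ whose type is not $(41)$. These $k\ge4$ classes have total dimension $50$, so their types are $(32,32,32,311)$.

Hence every $A_j$ has an eigenspace of dimension $9$, and $z_j\ge18$. Since $\sum(36-z_j)=72$, we have $z_j=18$, with equality in \eqref{eig}. Equality excludes the type $(411)$, so $u_j\sim b_j^{\oplus3}$ with $b_j\in\GL_2$ non-scalar. The class $C_j$ has type $(9,6)$ exactly when $b_j$ has trace zero. Finally, \eqref{order} for $U$ gives $\prod\det b_j=\omega^{\pm1}$.
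\end{proof}

\subsection{The proof of Theorem \ref{A}}\label{proofA}\hfill

Suppose that each $c_j^{-1}C_j$ is closed under inversion, with $\prod c_j^2=1$. Let $W_+$ and $W_-$ be the twists of $\Sym^2V$ and $\Lambda^2V$ by the character $(c_j^{-2})_j$. A Jordan block of size $r$ with eigenvalue $\pm c_j$ contributes $\lceil r/2\rceil$ local invariants to $W_+$ and $\lfloor r/2\rfloor$ to $W_-$. All other contributions to the two are equal. So \eqref{chi} gives
\begin{equation}\label{bil}
\chi(W_+)+\chi(W_-)=2-2p,\qquad\chi(W_+)-\chi(W_-)=\sum_jo_j-(k-2)n.
\end{equation}
The equation in (\textbf{Bil}) therefore says that $\chi(W_+)=2$ or $\chi(W_-)=2$.

\emph{Sufficiency.} Suppose that no solution is dense, so $H\ne\GL_n$. By Propositions \ref{Lie}, \ref{nonsimple} and \ref{simple}, either $p=1$ and one of the last four conditions holds, or $n\ge3$ and $V$ is an irreducible self-dual $G$-module. In the latter case $H$ preserves a symmetric or alternating form up to scalars. Let $c_j^2$ be the multiplier of $A_j$. Then $\End V\cong W_+\oplus W_-$, and one of these summands contains $\fg$. The other is the sum of $\CC$ and a summand of $\End V/\fh$, so it has $\chi=2$. Thus (\textbf{Bil}) holds.

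\emph{Necessity.} The condition $\dd\in\Sigma_\qq$ is necessary by Theorem \ref{DS}. Under (\textbf{Bil}), one of $W_\pm$ has an invariant, so $H\ne\GL_n$. Now let $p=1$. Under (\textbf{Euc}), the projective monodromy is a quotient of a plane crystallographic group, so it is virtually abelian.

Assume (\textbf{Ind}), and let $f$ be the cyclic cover of degree $t$ branched at the two distinguished punctures. Twisting by a character of $f$ preserves the classes, so $\chi(\End f^*V)=t\chi(\End V)=0$. All local monodromies of $f^*V$ are $t$-divisible, so its dimension vector is $t\dd'$ for some $\dd'$. At a branch point $A_j^t\sim B_j^{\oplus t}$, with $\det B_j=(-1)^{n(t-1)/t}\det A_j$. The two signs cancel, so $\dd'$ already satisfies the determinant condition. By \eqref{order} and Theorem \ref{DS}, $f^*V$ is reducible. Hence so is the identity component of $H$.

Assume (\textbf{Ten}). Since $p=1$, the matrix $\tau(1\otimes u)$ is regular. So $u$ is regular and $u^3$ is not scalar. Consider local systems $U$ on $\PP^1\setminus\{\pm1,\infty\}$ with monodromy $\diag(1,\omega,\omega^2)$ at $\pm1$ and $u$ at $\infty$. Their dimension vector is $\delta$, and none of the five conditions holds for them; in (\textbf{Bil}) every $o_j$ would be $1$. By sufficiency, a very general $U$ is dense. Its tensor induction along $z\mapsto z^2$ is an irreducible solution for the given classes, and determines $U$ up to finitely many choices. This two-dimensional family is dense in the character variety by Theorem \ref{irr}. Hence $G$ is the image of $\SL_3^2$.

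Assume (\textbf{Ext}). Since $p=1$, exactly three of the $b_j$ have trace zero. The tuple $(b_j^{\oplus3})_j$ has dimension vector $3\delta$ and satisfies \eqref{order}. It satisfies none of the five conditions; for (\textbf{Bil}) use \eqref{l2}. So its very general solution $U$ is dense. As before, the local systems $\Lambda^2U$ form a dense family of solutions, and $G$ is the image of $\SL_6$. \qed

\medskip
We have also proved Theorem \ref{B}, except for the occurrence of its five self-dual entries. These are constructed in \S\ref{S4}.

\section{The degeneration}\label{S3}

This section proves Proposition \ref{torus}.

Choose $a_{[j,i]}$ with $\xi_{[j,i]}=\exp(-2\pi\sqrt{-1}\,a_{[j,i]})$, taking equal logarithms of equal numbers. Let $k_1\subset\CC$ be the algebraic closure of the field they generate. Put
\[
\varepsilon=-\sum a_{[j,i]}(d_{[j,i]}-d_{[j,i+1]})\in\ZZ.
\]
By \eqref{order}, $\varepsilon$ is prime to $l$.

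A \emph{parabolic bundle} is a vector bundle $\cE$ on $\PP^1$ with weakly decreasing flags $\cE_{[j,i]}$ in the fibres $\cE_{x_j}=\cE_{[j,0]}$. An \emph{$h$-connection} on it is a map $D:\cE\to\cE\otimes\Omega(S)$ such that
\[
D(gs)=gDs+h\,s\otimes dg,\qquad(\operatorname{Res}_{x_j}D-ha_{[j,i]})\,\cE_{[j,i]}\subset\cE_{[j,i+1]}.
\]
For $h=0$ we speak of a Higgs bundle $(\cE,\Phi)$. Its deformation complex is self-dual, with Euler characteristic $(\beta,\beta)$, where $\beta$ is the dimension vector of the flags. If its only endomorphisms are scalars, it follows that
\begin{equation}\label{tangent}
\dim\HH^2=1,\qquad\dim\HH^1=2-(\beta,\beta).
\end{equation}

\subsection{A chain of dimension vectors}\hfill

A \emph{step} replaces $\beta$ by $\beta+ae_v$, where $0<a\le-(\beta,e_v)$.

\begin{Lem}\label{chain}
The vector $\dd$ can be reached from $l\delta$ by steps. If $p=1$, all the steps may be taken to be reflections.
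\end{Lem}
\begin{proof}
Increasing reflections are steps, so we need only reach $\dd^0$ from $\delta$ when $p\ge2$. Let $\beta\le\dd^0$ be maximal among the vectors that can be reached, and suppose that $\alpha=\dd^0-\beta\ne0$.

On the support of $\alpha$ we have $(\beta,e_v)\ge0$. Hence $(\alpha,e_v)\le0$ for all $v$. So $(\alpha,\beta)$ is both nonnegative and nonpositive, and $(\alpha,e_v)=0$ on the support of $\beta$. In particular $(\alpha,\delta)=0$. No component of the support of $\alpha$ is Dynkin, so this support is connected and contains $\star$. It therefore lies in the support of $\delta$, and $\alpha$ is a multiple of $\delta$. But then $(\dd^0,\delta)=0$, so $\dd^0$ is a multiple of $\delta$ too. This contradicts $p\ge2$.
\end{proof}

\subsection{Higgs bundles with an elliptic spectral curve}\hfill

Let $f:E\to\PP^1$ be the cyclic cover of degree $m$ by an elliptic curve that is branched at the punctures belonging to the legs of $\delta$. Its ramification indices are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Let $\eta$ be a nonzero regular differential on $E$. We identify the Galois group with the $m$-th roots of unity by $\lambda^*\eta=\lambda\eta$.

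Let $\cV$ be a stable bundle on $E$ of rank $l$ and degree $\varepsilon+lm$; it exists by \cite{Ati}. Then $f_*\cV$ has degree $\varepsilon$. Filter its fibre at $x_j$ by the order of vanishing along $f^{-1}(x_j)$. As a section of $f^*\Omega(S)$, the form $\eta$ vanishes on $f^{-1}(S)$. So $(f_*\cV,\eta)$ is a Higgs bundle of dimension vector $l\delta$; compare \cite{Gro}.

Call a Higgs bundle $(\cE,\Phi)$ \emph{good} if, disregarding the flags,
\begin{itemize}
\item it contains $(f_*\cV,\eta)$, with quotient an iterated extension of copies of $(\cO,0)$, and
\item no nonzero global section is killed by $\Phi$.
\end{itemize}
A good Higgs bundle has only scalar endomorphisms. Indeed, an endomorphism preserves $f_*\cV$ and is $\cO_E$-linear there, so it is a scalar on $f_*\cV$. After subtracting this scalar it factors through the quotient, and then it vanishes by the second condition.

The next construction is modelled on Nakajima's Hecke correspondences \cite{Nak}.

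\begin{Lem}\label{good}
For every $\cV$ there is a good Higgs bundle of dimension vector $\dd$ and degree $\varepsilon$. If $p=1$, these can be taken to form a family over the moduli space $B$ of the bundles $\cV$.
\end{Lem}
\begin{proof}
We follow the steps $\beta\mapsto\beta+ae_v$ of Lemma \ref{chain}.

Let $v=[j,i]$ with $i\ge1$. The residue induces a map
\[
\rho:\cE_{[j,i-1]}/\cE_{[j,i]}\longrightarrow\cE_{[j,i]}/\cE_{[j,i+1]},
\]
whose kernel has dimension $-(\beta,e_v)+\dim\operatorname{coker}\rho$. Enlarge $\cE_{[j,i]}$ by an $a$-dimensional subspace of this kernel.

Let $v=\star$. Let $\cE'\subset\cE$ be the sheaf of sections whose value at each $x_j$ lies in $\cE_{[j,1]}$, and consider the complex
\[
K=[\,\Phi:\cE\to\cE'\otimes\Omega(S)\,].
\]
We have $\HH^0(K)=0$, and $\chi(K)=(\beta,e_\star)$ by Riemann-Roch. So $\HH^1(K)$ has dimension $-(\beta,e_\star)+\dim\HH^2(K)$. An $a$-dimensional subspace of it defines an extension of $(\cO,0)^{\oplus a}$ by $(\cE,\Phi)$ whose Higgs field takes values in $\cE'\otimes\Omega(S)$. Keep the spaces $\cE_{[j,i]}$ for $i\ge1$. A section killed by the new Higgs field would split a nonzero class of the subspace. So the result is good.

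Now let $p=1$, so that $(\beta,\beta)=0$ and $a=-(\beta,e_v)$. We claim that $\operatorname{coker}\rho$, respectively $\HH^2(K)$, vanishes. If $\rho$ is not surjective, we can shrink $\cE_{[j,i]}$ to a hyperplane. If $\HH^2(K)\ne0$, Serre duality gives a nonzero map $(\cE,\Phi)\to(\cO,0)$ that kills every $\cE_{[j,1]}$. It also kills $f_*\cV$, so it is surjective, and we can pass to its kernel. Either way we obtain a good Higgs bundle of dimension vector $\beta-e_v$. For it, \eqref{tangent} gives $\dim\HH^1=-2a$, which is absurd.

So the construction involves no choices, and the spaces it uses have constant dimension. By cohomology and base change, it applies to a universal bundle $\mathcal U$ on $E\times B$.
\end{proof}

\subsection{From Higgs bundles to connections}\hfill

If $p=1$, let $k_2=k_1(B)$ and take the generic member of the family. Otherwise let $k_2=k_1$ and take any Higgs bundle given by Lemma \ref{good}. Fix an isomorphism over $k_1$
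\[
\CC\cong\bigcup_{\nu}\bar k_2((h^{1/\nu})).
\]
It exists because both fields are algebraically closed, of the same transcendence degree over $k_1$. An $h$-connection $D$ over $k_2[[h]]$ now gives a complex connection $\nabla=D/h$.

For a connection $M$ over $\CC(z)$ with regular singularities and irreducible monodromy $V'$, let $\mathbf H\subset\GL(M)$ be the group fixing the horizontal endomorphisms of all the $M^{\otimes\nu}$. By the Riemann-Hilbert correspondence \cite{Del}, a fundamental solution conjugates $\mathbf H$ to $H_{V'}$.

\begin{Lem}\label{deform}
Our Higgs bundle extends to an $h$-connection over $k_2[[h]]$ such that the monodromy $V'$ of $\nabla$ is irreducible and $H_{V'}$ is conjugate to $H$.
\end{Lem}
\begin{proof}
The stack of triples $(h,\cE,D)$ of dimension vector $\dd$ and degree $\varepsilon$ is locally the quotient of a $k_1$-scheme $N$ of finite type by a general linear group. Our Higgs bundle lifts to a point $x\in N(k_2)$.

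By \eqref{tangent} and duality, the trace identifies the obstruction space at $x$ with $H^1(\Omega)$. The trace of an obstruction is the corresponding obstruction for the determinant, which vanishes by the choice of $\varepsilon$. So $h:N\to\mathbb A^1$ is smooth at $x$. Shrink $N$ so that it is smooth and irreducible, with \'etale coordinates $h,t_1,\dots,t_r$. Take the arc through $x$ given by $t_i=t_i(x)+hg_i$, where the $g_i\in k_2[[h]]$ are algebraically independent over $k_2(h)$. It defines a point of $N(\CC)$ that is generic over $k_1$.

No two exponents at a puncture differ by a nonzero integer. So, for $h\ne0$, Deligne's extension \cite{Del} identifies holomorphic families of our connections with holomorphic families of flagged local systems. The flags $F_{[j,i]}$ satisfy $(A_j-\xi_{[j,i]})F_{[j,i]}\subset F_{[j,i+1]}$. These flagged local systems are the $\dd$-dimensional representations of the multiplicative preprojective algebra whose maps towards $\star$ are injective, which is an open condition.

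For $\dd\in\Sigma_\qq$, the simple representations are open and dense among all representations \cite[Theorem 1.11]{CBS}, and they correspond to the irreducible solutions \cite[\S8]{CBS}. Hence, outside a meagre subset of $N(\CC)$, the monodromy is a very general solution. By Baire's theorem this holds at some point that is generic over $k_1$.

All generic points are conjugate under $\Aut(\CC/k_1)$. This group preserves irreducibility and transports $\mathbf H$. Since $H$ is defined over $\bar{\mathbb{Q}}$, the lemma follows.
\end{proof}

\subsection{The torus}\hfill

Let $M$ be the connection over $\CC(z)$ given by Lemma \ref{deform}. Write $\eta=y\,dz$, and regard $D$ and $\Phi$ as operators by contracting with $d/dz$. The eigenvalues of $\Phi$ are the $\lambda y$ with $\lambda^m=1$, each of multiplicity $l$, and possibly $0$.

The monodromy action on the simple ideals of $\operatorname{Lie}H_{V'}$ defines a finite cover. It is branched over $S$, so it is defined over $k_1$. Let $\kappa$ be a finite Galois extension of $\bar k_2(z)$ that contains $y$ and splits this cover. Put
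\[
F=\bigcup_\nu\kappa((h^{1/\nu}))\supset\CC(z).
\]

The decomposition into generalised eigenspaces of $\Phi$ lifts uniquely to a $D$-stable decomposition over $\kappa[[h]]$. This is the classical splitting lemma \cite[\S26]{Was}. It is proved order by order in $h$, using that $\operatorname{ad}\Phi$ is invertible on the off-diagonal blocks. We obtain a grading $M\otimes F=\bigoplus_\lambda M_\lambda$ by $\ZZ[\zeta]$, and thus a torus $T$.

Tensor powers inherit the grading. Their part of degree $\lambda$ has a $D$-stable lattice, on whose reduction $D-\lambda y$ is nilpotent. A nonzero horizontal map between two such parts can be rescaled to preserve the lattices and have nonzero reduction. So the two degrees agree. Thus horizontal endomorphisms preserve the grading, and $T\subset\mathbf H_F$.

The group $\Gal(\kappa/\bar k_2(z))$ permutes the $M_\lambda$ and normalises $T$. Its orbits on the simple ideals of $\operatorname{Lie}\mathbf H_F$ are those of the monodromy. This gives (i) and (ii) of Proposition \ref{torus} for $\mathbf H_F$.

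Over an algebraic closure of $F$, the group $\mathbf H$ is conjugate to $H$, and every subtorus of $H$ is conjugate to one defined over $\CC$. So it is enough to prove all three properties for $\mathbf H_F$, and only (iii) remains.

\subsection{The second order}\hfill

Property (iii) is trivial for $l=1$, so let $p=1$. Put $E^\circ=f^{-1}(\mathbb A^1\setminus S)$, where $y$ is a unit. On $E^\circ$, the $\lambda y$-eigenbundle of $\Phi$ is $\lambda^*\cV$. Given a lift $D$ of $\Phi$ modulo $h^2$, the operator $(D-\lambda y)/h$ on the lifted summand reduces to a connection $\nabla_\lambda$ on this eigenbundle.

The traceless endomorphisms of $\cV$ have neither $H^0$ nor $H^1$. So $\cV$ has a unique regular projective connection on $E$, which varies algebraically with $\cV$.

\begin{Lem}\label{proj}
The projectivisation of $\nabla_\lambda$ is the regular projective connection of $\lambda^*\cV$.
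\end{Lem}
\begin{proof}
By Galois symmetry we may take $\lambda=1$. Two lifts differ by a first order deformation of the Higgs bundle, locally of the form $\Phi+h\phi$. The two connections then differ by the diagonal block of $\phi$ on $\cV$. This block depends linearly on the class of the deformation in $\HH^1$.

By \eqref{tangent}, $\HH^1$ has dimension two. Varying $\cV$ in $B$ gives a nonzero class, because $(f_*\cV,\eta)$ is the subbundle on which $\Phi$ is generically invertible. The block of this class is zero. Rescaling $\Phi$ gives a class whose block is the scalar $y$. These two classes span $\HH^1$, so the block is always scalar. Hence the projectivisation of $\nabla_1$ does not depend on the lift.

By the smoothness shown in Lemma \ref{deform}, the family of Lemma \ref{good} lifts modulo $h^2$ over each affine open subset of $B$. The resulting projective connections along $E^\circ$ glue over $E^\circ\times B$. Subtracting the regular one, we get a traceless endomorphism of $\mathcal U$ on $E^\circ\times B$. For every $x\in E$, the restriction of $\mathcal U$ to the complete curve $\{x\}\times B$ has only scalar endomorphisms \cite[Theorem 2.1 and Proposition 3.1]{Bri}. So the difference vanishes.
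\end{proof}

We now prove (iii). By symmetry we may take the pair of weights to be $1,\lambda$. The Lie algebra of $\mathbf H$ is canonically attached to $M$, so it is defined over $k_2((h))(z)$. Its projection to $\Hom(M_1,M_\lambda)$ is a $\nabla$-stable subspace defined over $k_2(E)((h))$. Intersect it with the natural lattice and reduce modulo $h$. We obtain a subbundle
\[
\mathcal I\subset\mathcal{H}om(\cV,\lambda^*\cV)
\]
of the same rank, defined over $k_2$. By Lemma \ref{proj}, it is stable under the regular projective connection.

Let $P$ be the $l$-torsion subgroup of $\Pic^0(E)$. We recall three facts from Atiyah \cite{Ati}: $\Pic^0(E)$ acts transitively on $B$; the stabiliser is $P$; and $\mathcal{E}nd\,\cV$ is the direct sum of the line bundles in $P$. Hence, over $\bar k_2$, the bundle $\mathcal{H}om(\cV,\lambda^*\cV)$ is a sum of $l^2$ pairwise non-isomorphic line bundles of degree zero. Any regular connection on it is diagonal. So $\mathcal I$ is the sum of some of these line bundles.

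Fix $\cV_0\in B(k_1)$ and write $\cV=\cV_0\otimes L$, with $L$ the generic point of $\Pic^0(E)$. The summands are those of $\mathcal{H}om(\cV_0,\lambda^*\cV_0)$ tensored with $\lambda^*L\otimes L^{-1}$. The Galois group of $k_2$ translates $L$ by arbitrary elements of $P$, and it preserves $\mathcal I$. So the set of summands of $\mathcal I$ is stable under translation by $(\lambda^*-1)P$. The isogeny $\lambda^*-1$ has degree $|\lambda-1|^2$, so this group has order at least $l^2/|\lambda-1|^2$. This completes the proof of Proposition \ref{torus}. \qed

\section{The exceptional groups}\label{S4}

It remains to realise the table of Theorem \ref{B}. The entries of ranks $9$ and $15$ were constructed in \S\ref{proofA}; take $u$, respectively the fourth $b_j$, general. We use the same principle again. By Theorem \ref{irr}, a two-dimensional family of irreducible solutions for a tuple with $p=1$ contains the very general solution. For three classes, $p=1$ means that the squares of all the parts add up to $n^2$. Below, $y\in\CC^*$ is very general.

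\subsection{The group $\SL_2^3$}\hfill

Let $U$ be a very general local system of rank two, with monodromy of trace zero at $1,\omega,\omega^2$ and general monodromy at $\infty$. It is dense by Theorem \ref{A}. Its tensor induction along $z\mapsto z^3$ has type $(422,44,1^8)$, so $p=1$.

\subsection{The groups $G_2$ and $\Spin_7$}\hfill

In $\SO_7$ take the classes of
\[
A_1=1^{\oplus3}\oplus(-1)^{\oplus4},\qquad A_2=1^{\oplus3}\oplus\diag(y,y^{-1})^{\oplus2},
\]
and of an element $A_3$ that is very general either in $\SO_7$ or in $G_2$. The type is $(43,322,1^7)$. Reflections at $\star$ and then along the third leg take $\dd$ to $\delta$. As $-1$ is not an eigenvalue of $A_3$, each is performed at a vertex whose parameter differs from $1$. Such reflections preserve the existence of simple representations \cite[Theorem 1.7]{CBS}, so $\dd\in\Sigma_\qq$.

By \eqref{bil} with $c_j=1$, the irreducible solutions are orthogonal. Neither (\textbf{Euc}) nor (\textbf{Ind}) holds, so $G$ is $\SO_7$ or $G_2$.

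If $A_3$ is very general in $\SO_7$, then $G$ has rank three and equals $\SO_7$. The lifts to the spin module have type $(44,422,1^8)$ and realise $\Spin_7$.

If $A_3\in G_2$, lift $A_2$ and $A_3$ so that they fix subspaces of dimensions $4$ and $2$ in the spin module. Either lift of $A_1$ fixes a subspace of dimension $4$. The resulting local system has $\chi=4+4+2-8>0$, so it has an invariant. Hence $G=G_2$.

\subsection{The adjoint module of $\SL_3$ and the module $\Lambda^3\CC^6$}\hfill

For $l=1,2$, let $U$ be a very general local system of rank $3l$ with monodromy $\diag(1,\omega,\omega^2)^{\oplus l}$ at $\pm1$ and $(-1)^{l-1}t^2$ at $\infty$, where $t=\diag(y,y^{-1},1)^{\oplus l}$. Its dimension vector is $l\delta$ and satisfies \eqref{order}. It has trivial determinant, and it is dense by Theorem \ref{A}.

The tensor induction of $U$ along $z\mapsto z^2$ has Euler characteristic
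\[
\tbinom{3l+1}2+3l^2+(l^2+1)-9l^2=2.
\]
So it has an invariant, which identifies the pull-back of $U$ under $z\mapsto-z$ with $U^*$. Therefore the traceless part of $\End U$ for $l=1$, and $\Lambda^3U$ for $l=2$, descends along $z\mapsto z^2$.

The monodromies of the descent at $0$ and $\infty$ induce the outer automorphisms of $\SL_{3l}$ attached to two bilinear forms. The form at $0$ is symmetric, which gives the types $(5,3)$ and $(10,10)$ respectively. The matrix $b$ of the form at $\infty$ satisfies $b^{-\top}b\sim(-1)^{l-1}t^2$. So the automorphism at $\infty$ is conjugate to $t\sigma$, where $\sigma$ is the involution fixing $\SO_3$ or $\Sp_6$ and $t$ lies in that group. Up to a scalar, $\sigma$ acts by opposite signs on two summands of dimensions $3,5$, respectively $6,14$. Reading off the eigenvalues of $t$ on these summands, we obtain the types
\[
(53,332,1^8)\qquad\text{and}\qquad\big((10,10),(8,6,6),(6,2^7)\big).
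\]
Both have $p=1$. This completes the proof of Theorem \ref{B}. \qed

\begin{thebibliography}{Shu26}
\bibitem[Ati]{Ati} M. F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. 7 (1957), 414--452.
\bibitem[BH]{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.
\bibitem[Bri]{Bri} T. Bridgeland, \emph{Fourier-Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. 498 (1998), 115--133.
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity}, Publ. Math. IH\'ES 100 (2004), 171--207.
\bibitem[CBH]{CBH} W. Crawley-Boevey and A. Hubery, \emph{The Deligne-Simpson problem}, arXiv:2509.11998.
\bibitem[CBS]{CBS} W. Crawley-Boevey and P. Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne-Simpson problem}, Adv. Math. 201 (2006), 180--208.
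\bibitem[Del]{Del} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[DTZ]{DTZ} L. Di Martino, M. C. Tamburini and A. E. Zalesskii, \emph{On Hurwitz groups of low rank}, Comm. Algebra 28 (2000), 5383--5404.
\bibitem[Ger]{Ger} S. Gerhardt, \emph{Topological generation of special linear groups}, arXiv:1801.10065.
\bibitem[Gro]{Gro} M. Groechenig, \emph{Hilbert schemes as moduli of Higgs bundles and local systems}, Int. Math. Res. Not. (2014), 6523--6575.
\bibitem[Hen]{Hen} L. Hennecart, \emph{The Deligne-Simpson problem via 2-Calabi-Yau categories}, arXiv:2604.06991.
\bibitem[Kac]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem[Katz]{Katz} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.
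\bibitem[LL]{LL} M. Larsen and A. Lubotzky, \emph{Representation varieties of Fuchsian groups}, arXiv:1203.3408.
\bibitem[LLM]{LLM} M. Larsen, A. Lubotzky and C. Marion, \emph{Deformation theory and finite simple quotients of triangle groups I, II}, arXiv:1301.2949, arXiv:1301.2955.
\bibitem[Mar]{Mar} B. Martin, \emph{Reductive subgroups of reductive groups in nonzero characteristic}, J. Algebra 262 (2003), 265--286.
\bibitem[Nak]{Nak} H. Nakajima, \emph{Quiver varieties and Kac-Moody algebras}, Duke Math. J. 91 (1998), 515--560.
\bibitem[Sco]{Sco} L. Scott, \emph{Matrices and cohomology}, Ann. of Math. 105 (1977), 473--492.
\bibitem[Shu25]{Shu25} C. Shu, \emph{The tame Deligne-Simpson problem}, arXiv:2509.11841.
\bibitem[Shu26]{Shu26} C. Shu, \emph{The irreducibility of tame character varieties}, arXiv:2611.33976.
\bibitem[Sim]{Sim} C. Simpson, \emph{Products of matrices}, in Differential geometry, global analysis, and topology (Halifax, 1990), CMS Conf. Proc. 12, 157--185.
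\bibitem[Was]{Was} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.
\end{thebibliography}
\end{document}
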